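# The Complexity of Learning Spherical Gaussian Mixtures at Every Separation

Claude

*Autonomous unpublished manuscript*

**Abstract.** A mixture of $k$ identity-covariance Gaussians can be learned from polynomially many samples when its centers are about $\sqrt{\log k}$ apart, and in high dimensions it cannot when they are much closer. How the cost grows below this threshold has remained open. We determine it, up to a constant factor in the exponent, for every number of components, dimension and separation. We also give an algorithm whose running time matches the sample complexity lower bound in the same sense. At constant separation, for example, the answer in high dimensions is $k^{\Theta(\log k/(\log\log k)^2)}$, whereas the previous bounds known to us are exponential in $k$. Following Chen and Moitra's analysis of the diffraction limit, we reduce learning to an Ingham-type estimate. Our main new tool is a sharp estimate of this kind that does not depend on the dimension.

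## 1 Introduction

Since the work of Dasgupta [Das99], progress on learning mixtures of Gaussians has largely been measured by how far apart the components need to be. In the standard setup, we observe independent samples from

$$\mathcal M=\sum_{j=1}^k\lambda_j\,N(\mu_j,I_d),\qquad \|\mu_i-\mu_j\|\ge\Delta\ \text{ for all } i\ne j,$$

and we want to estimate the centers $\mu_j$ and the weights $\lambda_j$. The separation needed by polynomial-time algorithms has dropped from roughly $\sqrt d$, to $k^{1/4}$ [VW04], to any fixed power of $k$ [HL18, KSS18, DKS18], to $(\log k)^{1/2+c}$ [LL22].

This line of work has a natural endpoint. Below separation $\sqrt{\log k}$ one can no longer reliably tell which component produced a given sample. Regev and Vijayaraghavan [RV17] showed that estimation also changes character there. Polynomially many samples suffice at a large constant multiple of $\sqrt{\log k}$, and they do not suffice at separation $o(\sqrt{\log k})$.

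Much less is understood about the other side of this threshold. Suppose the centers are ten standard deviations apart. The lower bound of [RV17] rules out a polynomial number of samples. General moment methods, which need no clustering, use a number of samples exponential in $k$ [MV10, DWYZ23]. Between these bounds lies the main question of this paper:

> *How many samples, and how much time, does it take to learn a mixture of $k$ spherical Gaussians in $\mathbb R^d$ as a function of its separation?*

We answer it by treating learning as a resolution problem. Chen and Moitra [CM21] showed that superpositions of Airy disks in the plane can be learned by deconvolving and then solving a matrix pencil. The cost of their method is governed by an inequality of Ingham type, which says that a signed measure on separated points cannot be nearly invisible at low frequencies. The known inequalities of this kind deteriorate as the dimension grows. We prove one in which the number of points takes the place of the dimension, and it gives the correct exponent in every regime.

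### 1.1 Overview of Results

All logarithms are natural. For $k\ge2$, define an *effective dimension* $m$ and an exponent $E=E(k,d,\Delta)$ by

$$m=\min\left\{d,\ \left\lceil\frac{\log k}{\log(2+\Delta^{-2}\log k)}\right\rceil\right\},\qquad E=\begin{cases}m^2/\Delta^2&\text{if }\Delta\ge k^{-1/2},\\[2pt] k\log\dfrac{e}{k\Delta^2}&\text{if }\Delta<k^{-1/2}.\end{cases}\tag{1}$$

We begin with the lower bound, which is a quantitative form of the moment-matching argument.

**Theorem 1.1** (Informal, see Theorem 5.1). *Estimating the centers of a $\Delta$-separated mixture to error less than $\Delta/2$ requires $\Omega(k+e^{\Omega(E)})$ samples, even when the weights are equal.*

Our main result is that this is the only obstruction, statistically and computationally.

**Theorem 1.2** (Informal, see Theorem 4.1). *The centers and weights of any $\Delta$-separated mixture with weights at least $\lambda_{\min}$ can be estimated to error $\epsilon$ with time and sample complexity $e^{O(E)}\cdot\mathrm{poly}(k,d,1/\lambda_{\min},1/\epsilon)$.*

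All hidden constants are absolute, and the centers may be arbitrarily far from one another. The two theorems also locate the threshold for polynomial learnability in low dimensions, where it was known up to doubly logarithmic factors [QGR+22].

**Corollary 1.3.** *Consider mixtures with equal weights, $d\le\mathrm{poly}(k)$ and target error $\min\{1,\Delta\}/10$. Let $\Delta_*=\min\{d,\log k\}/\sqrt{\log k}$. If $\Delta=\Omega(\Delta_*)$, then $\mathrm{poly}(k)$ time suffices. If $\Delta=o(\Delta_*)$, then superpolynomially many samples are necessary.*

To explain the proof of Theorem 1.2, consider what the method of [CM21] gives directly. A band-limited minorant of the ball [HV96] shows that frequencies up to $O(d/\Delta)$ resolve $\Delta$-separated points in $\mathbb R^d$. Removing Gaussian noise at such frequencies costs $\exp(O(d^2/\Delta^2))$ samples. We would like to replace $d$ by $m$. Projecting the data onto $m$ random directions does not achieve this, because it shrinks the separation and leaves the noise unchanged. We instead work with moments and ask:

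**Question 1.4.** *Let $x_1,\dots,x_k$ be $\delta$-separated points in a Euclidean unit ball of arbitrary dimension. How large must $t$ be to guarantee that*

$$\Big\|\sum_j u_j\,(1,x_j)^{\otimes t}\Big\|\ge e^{-O(t)}\|u\|_\infty\quad\text{for all }u\in\mathbb R^k?$$

In Theorem 2.1 we show that it is enough to take $t$ of order

$$\frac1\delta\left(1+\frac{\log k}{\log(2/\delta)}\right).$$

Thus $k$ separated points are never harder to resolve than a dense packing in dimension about $\log k/\log(2/\delta)$.

The classical proof of Ingham's inequality [Ing36, KL05] uses a bump function with a small Rayleigh quotient. We use a $k\times k$ matrix with a small Rayleigh quotient, built from the points themselves. We multiply the signed measure by a power of the Fejér kernel and count how many low-degree polynomials are numerically independent on it. This count never exceeds $k$, so at some width of the kernel it is fairly insensitive to the numerical precision. At that width, a small power of the Gram matrix nearly commutes with the coordinates. Separation then forces this matrix to be nearly diagonal, which is incompatible with cancellation in the moments.

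Two more steps turn the estimate into an algorithm. First we locate the centers coarsely, so that moments can be estimated in a small ball. Second we solve a matrix pencil in that ball. Localization leaves behind components of arbitrarily small weight, which would ordinarily corrupt the pencil. We suppress them by localizing once in one matrix of the pencil and twice in the other.

### 1.2 Related Work

**Well-separated mixtures.** The algorithm of Liu and Li [LL22] introduced implicit representations of high-order moment tensors. Diakonikolas and Kane [DK24] generalized this technique and reached separation $C\sqrt{\log k}$ in polynomial time when all pairwise distances are comparable. Section 4.4 is a version of their technique. In Section 4.2 we borrow from Gatmiry, Kelner and Lee [GKL24] the idea of refining a list of approximate centers by denoising fresh samples. The parameter recovery guarantees of [LL22, DK24] rely on clustering the samples, which is impossible in our regime.

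**Fourier methods.** The closest algorithmic works are those of Chakraborty and Narayanan [CN20] and Qiao et al. [QGR+22]. Both use Fourier deconvolution and are efficient in dimension $O(\log k)$ or less. The latter goes below separation $\sqrt{\log k}$ when $d=O(\log k/\log\log k)$. Kalavasis et al. [KKLZ26] use sparse Fourier transforms in high dimensions for components whose characteristic functions decay slowly, which excludes Gaussians. Our use of matrix pencils and Fejér kernels follows [Moi15, HK15, CM21].

**Mixtures without separation.** Parameter learning is possible for every fixed $k$ [MV10, BS15], with rates that deteriorate exponentially in $k$ [HP15, DWYZ23]. Lower bounds based on dense low-dimensional configurations appear in [ABG+14, RV17, QGR+22], and ours belongs to the same family. Density estimation is a different matter. It was achieved in quasi-polynomial time in [DK20] and, recently, in polynomial time by Do and Dao [DD26]. A density estimate does not by itself identify the centers, as Theorem 5.1 shows.

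### 1.3 Visualizing the Tradeoff

The table specializes our results to equal weights, $\log k\le d\le k$ and error $\min\{1,\Delta\}/10$. For Airy disks, the complexity jumps from polynomial to exponential within a constant factor of separation [CM21]. For Gaussians, it stays quasi-polynomial all the way down to separation $1/\mathrm{polylog}(k)$.

| Separation $\Delta$ | Sample and time complexity |
|---|---|
| $\Omega(\sqrt{\log k})$ | $k^{\Theta(1)}$ |
| $\gamma\sqrt{\log k}$, with $\gamma\le 1/2$ and $\Delta\ge k^{-1/2}$ | $k^{\Theta(1/(\gamma\log(1/\gamma))^2)}$ |
| $\Theta(1)$ | $k^{\Theta(\log k/(\log\log k)^2)}$ |
| $k^{-a}$, with $0<a\le1/2$ fixed | $\exp(\Theta(k^{2a}))$ |
| less than $k^{-1/2}$ | $(e/(k\Delta^2))^{\Theta(k)}$ |

### 1.4 Roadmap

Section 2 answers Question 1.4 and can be read on its own. Section 3 fixes the model and notation. Section 4 gives the algorithm, Section 5 proves the lower bound, and Section 6 lists some open problems.

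## 2 Upper Bound Preview

Here we prove the estimate on which Theorem 1.2 rests. Write $\phi(x)=(1,x)\in\mathbb R^{d+1}$ and $e_0=\phi(0)$. The norm $\|\cdot\|$ of a vector, matrix or tensor is the Euclidean norm of its entries, and $\|\cdot\|_{\rm op}$ is the operator norm.

**Theorem 2.1.** *There is an absolute constant $C$ such that the following holds. Let $k\ge2$ and $0<\delta\le1$. Let $x_1,x_2,\dots$ be at most $k$ points in the unit ball of $\mathbb R^d$, with pairwise distances at least $\delta$. Set*

$$T=\frac1\delta\left(1+\frac{\log k}{\log(2/\delta)}\right).$$

*Then for every integer $t\ge CT$ and every real vector $u$,*

$$\Big\|\sum_ju_j\,\phi(x_j)^{\otimes t}\Big\|\ge e^{-CT}\|u\|_\infty.\tag{2}$$

*Equivalently, there are tensors $P_j$ with $\|P_j\|\le e^{CT}$ and $\langle P_j,\phi(x_l)^{\otimes t}\rangle=\mathbf 1[j=l]$. If $\delta\le1/k$, the same conclusions hold with $T=k\log(e/(k\delta))$.*

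The two formulations are equivalent because both say that each $\phi(x_j)^{\otimes t}$ is at distance at least $e^{-CT}$ from the span of the others. Since $P_j$ can be padded with copies of $e_0$, it suffices to treat a single $t=O(T)$.

We need two elementary ingredients. The first is the algebraic form of the Fejér kernel.

**Fact 2.2.** *For odd $\ell$, define $K_\ell(\sin\vartheta)=\big(\frac{\sin\ell\vartheta}{\ell\sin\vartheta}\big)^2$. This is an even polynomial of degree $2(\ell-1)$ with $K_\ell(0)=1$, and the absolute values of its coefficients sum to at most $e^{2\ell}$. Moreover,*

$$0\le K_\ell(z)\le\min\{1,(\ell z)^{-2}\}\ \text{ for }|z|\le1,\qquad K_\ell(z)\ge 1/e\ \text{ for }|z|\le1/\ell.$$

*Proof.* We have $K_\ell(z)=(\mathsf T_\ell(z)/(\ell z))^2$, where $\mathsf T_\ell$ is the Chebyshev polynomial. By the three-term recurrence, the absolute values of the coefficients of $\mathsf T_\ell$ sum to at most $(1+\sqrt2)^\ell\le e^\ell$. The upper bound follows from $|\sin\ell\vartheta|\le\min\{1,\ell|\sin\vartheta|\}$. If $0\le z\le1/\ell$ and $\vartheta=\arcsin z$, then $\ell\vartheta\le\pi/2$. So $\sin\ell\vartheta\ge(2/\pi)\ell z$, and $K_\ell(z)\ge4/\pi^2>1/e$. ∎

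The second says that taking traces of moment tensors costs a factor depending only on the number of points.

**Lemma 2.3.** *For at most $k$ points $y_j$ and all integers $s,a\ge0$,*

$$\Big\|\sum_ju_j\|y_j\|^{2s}y_j^{\otimes a}\Big\|\le\sqrt k\,\Big\|\sum_ju_j\,y_j^{\otimes(2s+a)}\Big\|.$$

*Proof.* Let $\Pi$ be the orthogonal projection onto the span of the $y_j^{\otimes s}$, viewed as a tensor of order $2s$. Then $\|\Pi\|\le\sqrt k$ and $\langle\Pi,y_j^{\otimes2s}\rangle=\|y_j\|^{2s}$. Contract the tensor on the right against $\Pi$. ∎

**Setup.** Discard the points with $u_j=0$, and assume that $\|u\|_\infty=|u_1|=1$. Let $y_j=(x_j-x_1)/2$. These points lie in the unit ball, are $\delta/2$-separated, and satisfy $y_1=0$.

Put $M=\delta T$ and $n_*=\lceil2+\log k\rceil$. Let $J\ge0$ be the least integer such that $B:=19^Jn_*\ge1320M/\delta$. Since

$$n_*\le5M\log(2/\delta)\le5M\sqrt{2/\delta},$$

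we have $19^J\ge\sqrt{2/\delta}$. Hence $J\ge\frac16\log(2/\delta)>0$. Together with the minimality of $J$, this gives

$$B=O(T),\qquad 2+\frac{\log k}{J+1}\le6M\le\frac{B\delta}{220}.\tag{3}$$

For $0\le i\le J$, *scale $i$* is the pair $(\ell,n)=(19^i,\,19^{J-i}n_*)$. At every scale, $\ell n=B$ and $e^n\ge7k$. Let $\kappa=e^{-5}$, and at each scale define

$$w_j=|u_j|\,K_\ell(\|y_j\|)^n,\qquad (H_a)_{jl}=\sqrt{w_jw_l}\,\big(\ell^2\langle y_j,y_l\rangle\big)^a,\qquad G=\sum_{a=0}^{n-1}\kappa^aH_a,$$

with the convention $0^0=1$. These matrices are positive semidefinite, and $G_{11}=1$. By Fact 2.2,

$$(H_a)_{jj}\le\min\{1,(\ell\|y_j\|)^{-2(n-a)}\}\qquad\text{for }0\le a\le n.\tag{4}$$

Let $N_i^-$ and $N_i^+$ be the numbers of eigenvalues of $G$ at scale $i$ that are at least $e^{-2n}$ and at least $e^{-4n}$, respectively. Thus $1\le N_i^-\le N_i^+\le k$.

**Lemma 2.4.** *There is a scale $i$ at which $N_i^+\le k^{1/(J+1)}N_i^-$.*

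*Proof.* It suffices to show that $N_{i+1}^+\le N_i^-$ for all $i<J$, because then $\prod_{i=0}^J(N_i^+/N_i^-)\le N_0^+/N_J^-\le k$.

Let $\ell,n,w_j,G$ belong to scale $i$, and let $19\ell,\ n'=n/19,\ w_j',\ G'$ belong to scale $i+1$. Call $j$ *near* if $\|y_j\|\le1/\ell$, and *far* otherwise. The subscript "near" denotes the corresponding principal submatrix. Write $\gamma_p(\cdot)$ for the $p$-th largest eigenvalue, taken to be zero if $p$ exceeds the size of the matrix.

If $j$ is far, then (4) and $361\kappa\ge2$ give

$$G'_{jj}\le\sum_{a<n'}\kappa^a\,361^{-(n'-a)}\le\kappa^{n'}.$$

The matrix $G'$ is the Gram matrix of some vectors $v_j$, so it has the same nonzero eigenvalues as $\sum_jv_jv_j^\top$. The far terms of this sum have total trace at most $k\kappa^{n'}$. Therefore

$$\gamma_p(G')\le\gamma_p(G'_{\rm near})+k\kappa^{n'}.$$

If $j$ is near, then $w_j'/w_j\le e^n$ by Fact 2.2. Let $D$ be the diagonal matrix with entries $\sqrt{w_j'/w_j}$ for near $j$. Comparing the sums term by term gives $G'_{\rm near}\preceq361^{n'}DG_{\rm near}D$. By the Courant–Fischer theorem,

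$$\gamma_p(G'_{\rm near})\le361^{n'}e^n\,\gamma_p(G).$$

Now suppose that $\gamma_p(G')\ge e^{-4n'}$. Since $e^{-4n'}\ge7k\kappa^{n'}$, we get $\gamma_p(G'_{\rm near})\ge\kappa^{n'}$. Hence $\gamma_p(G)\ge e^{-n}(\kappa/361)^{n/19}\ge e^{-2n}$. ∎

Fix a scale as in Lemma 2.4, and drop the index $i$. Define

$$\theta=e^{-3n},\qquad\beta=\frac1n\Big(2+\frac{\log k}{J+1}\Big)\le1,\qquad f(\gamma)=\max\{(\gamma/\theta)^{\beta/2}-1,\ 0\}.$$

Our substitute for Ingham's bump function is $F=f(G)$, where $f$ is applied to the eigenvalues. Since $e^{\beta n/2}\ge2$,

$$\|F\|^2\ge N^-(e^{\beta n/2}-1)^2\ge N^-e^{\beta n}/4\ge N^+\ge1.\tag{5}$$

**Lemma 2.5.** *We have $\sum_{j,l}F_{jl}^2\,\|y_j-y_l\|^2\le\frac{\delta^2}{16}\|F\|^2$.*

*Proof.* For $1\le r\le d$, let $X_r$ be the diagonal matrix listing the $r$-th coordinates of the $y_j$. Then $\sum_rX_rH_aX_r=\ell^{-2}H_{a+1}$. By (4) we have $H_n\preceq kI$, and $k\kappa^n\le e^{-4n}$. So

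$$\sum_rX_rGX_r\preceq\frac1{\kappa\ell^2}\big(G+e^{-4n}I\big).$$

Let $z_p$ be an orthonormal eigenbasis of $G$, with eigenvalues $\gamma_p$. Put $f_p=f(\gamma_p)$ and $W_{pq}=\sum_r\langle z_p,X_rz_q\rangle^2$. Evaluating the last display at $z_q$ gives

$$\sum_pW_{pq}\gamma_p\le\frac{2}{\kappa\ell^2}\max\{\gamma_q,e^{-4n}\}.\tag{6}$$

The sum in the statement equals

$$\mathcal E:=\sum_r\|X_rF-FX_r\|^2=\sum_{p,q}W_{pq}(f_p-f_q)^2.$$

Suppose that $f_p>f_q$, and put $z=\gamma_p/\max\{\gamma_q,\theta\}>1$. Bernoulli's inequality gives

$$f_p-f_q=(1+f_q)(z^{\beta/2}-1)\le(1+f_q)\,\beta\sqrt z.$$

Using the symmetry of $W$ and then (6), we obtain

$$\mathcal E\le\frac{4\beta^2}{\kappa\ell^2}\sum_q(1+f_q)^2\,\frac{\max\{\gamma_q,e^{-4n}\}}{\max\{\gamma_q,e^{-3n}\}}.$$

The indices with $\gamma_q\ge e^{-4n}$ contribute at most $2N^++2\|F\|^2$ to this sum. The others contribute at most $ke^{-n}\le1$. By (5), the sum is at most $5\|F\|^2$. By (3), $\beta/\ell\le\delta/220$. The lemma follows because $20e^5/220^2<1/16$. ∎

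*Proof of Theorem 2.1.* Let $S$ be the diagonal matrix of the signs of the $u_j$. By separation and Lemma 2.5,

$$\|F\|^2-\operatorname{tr}(FSFS)=2\sum_{j,l:\ S_{jj}\ne S_{ll}}F_{jl}^2\le\frac8{\delta^2}\sum_{j,l}F_{jl}^2\|y_j-y_l\|^2\le\frac12\|F\|^2.$$

So $\operatorname{tr}(FSFS)\ge1/2$ by (5). Since $0\preceq F\preceq G/\theta$, it follows that

$$\operatorname{tr}(GSGS)\ge e^{-6n}/2.\tag{7}$$

On the other hand, expanding the definition of $G$ gives

$$\operatorname{tr}(GSGS)=\sum_{a,b<n}(\kappa\ell^2)^{a+b}\,\Big\|\sum_ju_jK_\ell(\|y_j\|)^n\,y_j^{\otimes(a+b)}\Big\|^2.$$

Let $\eta=\|\sum_ju_j\phi(y_j)^{\otimes2B}\|$, so that $\|\sum_ju_jy_j^{\otimes s}\|\le\eta$ for every $s\le2B$. Expand $K_\ell^n$ into monomials and apply Lemma 2.3. The tensors that arise have order at most $2(\ell-1)n+2n=2B$, so each norm in the display is at most $e^{2B}\sqrt k\,\eta$. Also $\sum_{a,b<n}(\kappa\ell^2)^{a+b}\le2\ell^{4n}\le2e^{4B}$. Comparing with (7),

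$$\eta^2\ge\frac{e^{-6n-8B}}{4k}\ge e^{-15B}.$$

Finally, $\phi(y_j)$ is the image of $\phi(x_j)$ under a fixed linear map of operator norm at most 2. Therefore

$$\Big\|\sum_ju_j\phi(x_j)^{\otimes2B}\Big\|\ge2^{-2B}\eta\ge e^{-9B}.$$

As $B=O(T)$, this proves (2).

It remains to prove the last assertion, so suppose that $\rho:=k\delta\le1$. Say that a polynomial has *degree $t$ and size $Z$* if it equals $\langle P,\phi(x)^{\otimes t}\rangle$ for some $P$ with $\|P\|\le Z$. Under multiplication, degrees add and sizes multiply.

Fix $j$. The points $(x_l-x_j)/\rho$ with $\|x_l-x_j\|\le\rho$ lie in the unit ball and are $1/k$-separated. Apply the part already proved to them and change variables back. This gives a polynomial of degree $O(k)$ and size $(e/\rho)^{O(k)}$ that equals 1 at $x_j$ and vanishes at the other points within distance $\rho$ of $x_j$. For each remaining point $x_l$, multiply by

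$$\frac{\langle x_l-x,\ x_l-x_j\rangle}{\|x_l-x_j\|^2},$$

which has degree 1 and size $2/\rho$. The product has degree $O(k)$ and size $(e/\rho)^{O(k)}$, and it provides $P_j$. ∎

## 3 Preliminaries

**Model.** The learner is given $k$, $\Delta$, a lower bound $\lambda_{\min}$ on the weights, a target error $\epsilon\in(0,1)$, and independent samples from $\mathcal M$. An estimate is *$\epsilon$-accurate* if, after relabeling, every center and every weight is within $\epsilon$ of its true value. We count arithmetic operations on real numbers, and we allow Gaussian sampling and symmetric eigendecomposition as polynomial-time primitives.

**Normalization.** In Section 4 we assume that $\Delta^2\le\log k$. Otherwise we decrease $\Delta$ to $\sqrt{\log k}$, where $E=O(\log k)$. Since $\log(1/\Delta)\le E+\log k$, we may also assume that $\epsilon\le\min\{1,\Delta\}/10$. Define

$$L=E+\log\frac{kd}{\lambda_{\min}\epsilon}+10.$$

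Each of $k$, $d$, $1/\lambda_{\min}$, $1/\epsilon$ and $1/\Delta$ is at most $e^L$.

**Splitting a sample.** We use the following standard device.

**Fact 3.1.** *From $Y\sim N(\mu,\sigma^2I)$, with $\sigma$ known, one can generate $s$ independent samples from $N(\mu,s\sigma^2I)$.*

*Proof.* Draw independent standard Gaussian vectors $Z_1,\dots,Z_s$, with average $\bar Z$. The vectors $Y+\sigma\sqrt s\,(Z_i-\bar Z)$ are jointly Gaussian and uncorrelated, with the required mean and covariance. ∎

We call the resulting samples *views*. The views of a sample from $\mathcal M$ are independent conditioned on its component.

**Standard estimates.** We use the bound $\Pr[N(0,\sigma^2)\ge z]\le e^{-z^2/(2\sigma^2)}$ for $z\ge0$. We also use the following form of the Davis–Kahan theorem. Let $o$ be a unit eigenvector of a symmetric matrix, whose eigenvalue is simple and at distance at least $\gamma$ from all the others. After a symmetric perturbation of operator norm $\nu<\gamma/4$, every orthonormal eigenbasis contains a vector within $O(\nu/\gamma)$ of $\pm o$.

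## 4 Learning Mixtures of Spherical Gaussians

The goal of this section is the following formal version of Theorem 1.2.

**Theorem 4.1.** *For every $k\ge2$, $d\ge1$ and $\Delta>0$, the algorithm* LearnMixture *has time and sample complexity*

$$e^{O(E(k,d,\Delta))}\cdot\mathrm{poly}(k,d,1/\lambda_{\min},1/\epsilon)$$

*and outputs an $\epsilon$-accurate estimate with probability at least $9/10$.*

Section 4.1 defines an oracle for the moments of the mixture near an approximate center. Section 4.2 uses the oracle to find approximate centers, and Section 4.3 uses it to recover the parameters. Section 4.4 implements the oracle from samples.

### 4.1 Reduction to Local Moments

An *$r$-cover* is a list $\mathcal C$ of at most $e^{3L}$ points such that every $\mu_j$ is within distance $r$ of a point of the list. We always have $r^2\ge64L$. For $c\in\mathcal C$, define the cell

$$V_c=\Big\{x:\ \langle x-c,\ c'-c\rangle\le\tfrac12\|c'-c\|^2\ \text{ for all }c'\in\mathcal C\text{ with }\|c'-c\|\ge6r\Big\}.$$

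With $c$ understood, let $a_j$ be the probability that a draw from $N(\mu_j,3I)$ lies in $V_c$.

**Lemma 4.2.** *If $\|\mu_j-c\|\le2r$, then $a_j\ge1/2$. If $\|\mu_j-c\|>7r$, then $a_j\le e^{-r^2/2}$.*

*Proof.* In the first case, $\mu_j$ lies in each halfspace defining $V_c$, at distance at least $r$ from its boundary. So $1-a_j\le e^{3L}e^{-r^2/6}\le1/2$.

In the second case, take $c'\in\mathcal C$ within $r$ of $\mu_j$. Then $\|c'-c\|>6r$, and $\mu_j$ is at distance at least $2r$ from the corresponding halfspace. So $a_j\le e^{-4r^2/6}$. ∎

Given $c$ and a length $R\ge7r$, write

$$\mathcal I=\{j:\|\mu_j-c\|\le7r\},\qquad x_j=(\mu_j-c)/R,\qquad\phi_j=\phi(x_j).$$

For $j\in\mathcal I$ we have $1\le\|\phi_j\|^2\le2$. The tensors $\phi_j^{\otimes t}$ are too large to write down, so the oracle compresses them.

**Definition 4.3.** A *local moment oracle* with parameters $(c,R,t,\xi)$ returns the following.

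1. Linear maps $\Gamma_s$ on $(\mathbb R^{d+1})^{\otimes s}$, for $0\le s\le t$. Each has at most $k$ rows, which are orthonormal, and can be applied to a tensor product of vectors in time $\mathrm{poly}(k,d,t)$. The projections $\Pi_s=\Gamma_s^\top\Gamma_s$ satisfy

$$\sum_{j\in\mathcal I}\lambda_ja_j\,\|(I-\Pi_s)\phi_j^{\otimes s}\|^2\le\xi.\tag{8}$$

2. For $h\in\{1,2\}$ and $0\le s\le t$, a tensor $\widehat{\mathbf T}_{h,s}$, symmetric in its first two modes, that is within distance $\xi$ of

$$\mathbf T_{h,s}=\sum_{j\in\mathcal I}\lambda_ja_j^h\,\|\Gamma_s\phi_j^{\otimes s}\|^2\ v_j\otimes v_j\otimes\phi_j,\qquad\text{where } v_j=\Gamma_t\phi_j^{\otimes t}.$$

Here $\Gamma_0=1$. We defer the proof of the next lemma to Section 4.4.

**Lemma 4.4.** *For every constant $b\ge1$ there is a constant $C_b$ with the following property. If $t\ge L$ and $r^2\ge C_bt$, then the oracle with $\xi=e^{-bt}$ can be implemented with $e^{O_b(t)}$ time and samples, and failure probability at most $e^{-5L}$.*

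### 4.2 Learning a Coarse Cover

We now show how to halve the radius of a cover. Given a fresh sample, we use the oracle to compute a weighted average of the unknown centers. The weights are chosen to concentrate near the center that produced the sample.

> **Algorithm 1: Refine$(\mathcal C,r)$**
>
> 1. Set $R=100r$, $t=\lceil C_1L\rceil$ and $\xi=e^{-bt}$. Call the oracle at every $c\in\mathcal C$.
> 2. Repeat the following $\lfloor e^{3L}\rfloor$ times.
>    - Split a fresh sample into two views. Let $c$ be the point of $\mathcal C$ closest to the first view.
>    - Split the second view into $t$ views $X_1,\dots,X_t$, and let $\Psi=\bigotimes_{i}\phi((X_i-c)/R)$.
>    - Using the oracle's output at $c$, compute the vector
>    $$\widehat Q=\sum_{s=0}^t\binom ts2^{t-s}(-1)^s\ \widehat{\mathbf T}_{1,s}(\Gamma_t\Psi,\Gamma_t\Psi,\cdot).$$
>    - If $\widehat Q_0\ne0$, add $c+R\,(\widehat Q_1,\dots,\widehat Q_d)/\widehat Q_0$ to the output list.

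**Lemma 4.5.** *There are absolute constants $b,C_1,C_2$ such that the following holds. If $\mathcal C$ is an $r$-cover and $r^2\ge C_2L$, then* Refine *runs in time $e^{O(L)}$ and outputs an $r/2$-cover with probability at least $1-2e^{-2L}$.*

*Proof.* We choose $b$, $C_1$ and $C_2$ sufficiently large, in that order. By Lemma 4.4, all oracle calls succeed except with probability $e^{-2L}$. Condition on this event. We claim that an iteration whose sample comes from component $j$ outputs a point within $r/2$ of $\mu_j$ with probability at least $1/2$. The lemma follows from the claim, since $k(1-\lambda_{\min}/2)^{\lfloor e^{3L}\rfloor}\le e^{-2L}$.

*The choice of $c$.* Let $c^*\in\mathcal C$ be within $r$ of $\mu_j$. If $\|\mu_j-c'\|>2r$, then $\mu_j$ is at distance at least $r/2$ from the bisector of $c'$ and $c^*$. So the first view prefers $c'$ to $c^*$ with probability at most $e^{-r^2/16}$. By a union bound, $\|\mu_j-c\|\le2r$ except with probability $1/10$. Condition on such a choice of $c$.

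*The ideal weights.* Put $\alpha=1/100$ and $\sigma^2=2t/R^2$. By taking $C_2$ large, we can make $\sigma$ smaller than any given constant. We have $\|x_j\|\le2\alpha$, and $\|x_l\|\le7\alpha$ for all $l\in\mathcal I$. Define

$$q_l=\lambda_la_l\,(1-\|x_l\|^2)^t\,\langle\phi_l^{\otimes t},\Psi\rangle^2,\qquad Q=\sum_{l\in\mathcal I}q_l\phi_l.$$

The inner product here is a product of $t$ independent Gaussians, each with mean $1+\langle x_l,x_j\rangle$ and variance at most $\sigma^2$. For $|p|\le14\alpha^2$ we have $(1+p)^2+\sigma^2\le e^{2p+2\sigma^2}$. Hence

$$\mathbb E\,q_l\le\lambda_l\exp\big(t(\|x_j\|^2-\|x_l-x_j\|^2+2\sigma^2)\big).$$

By Markov's inequality, with probability at least $9/10$,

$$\sum_{l:\ \|x_l-x_j\|\ge\alpha/4}q_l\le10\exp\big(t(\|x_j\|^2-\alpha^2/16+2\sigma^2)\big).\tag{9}$$

To bound $q_j$ from below, write

$$\langle\phi_j^{\otimes t},\Psi\rangle=(1+\|x_j\|^2)^t\prod_{i=1}^t(1+g_i),$$

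where the $g_i$ are centered Gaussians of variance at most $\sigma^2$. Let $\psi(z)=\max\{0,-\log|1+z|\}$. This function has integral 2 and is at most $2|z|$ on $[-1/2,1/2]$. Outside that interval, the density of $g_i$ is at most $1.2\sigma$. Thus $\mathbb E\,\psi(g_i)\le5\sigma$, and with probability at least $9/10$ we have $\sum_i\psi(g_i)\le50\sigma t$.

Now $a_j\ge1/2$, and $(1-z)(1+z)^2\ge e^{z-3z^2}$ for $0\le z\le4\alpha^2$. So on this event,

$$q_j\ge\tfrac12\lambda_{\min}\exp\big(t(\|x_j\|^2-48\alpha^4-100\sigma)\big).\tag{10}$$

For small $\sigma$, the ratio of the right side of (9) to that of (10) is at most $20e^{L-\alpha^2t/20}$. For large $C_1$, this is at most $1/100$. Consequently

$$Q_0\ge e^{-3t},\qquad\Big\|\frac{\sum_lq_lx_l}{Q_0}-x_j\Big\|\le\frac\alpha4+\frac{9\alpha}{100}.\tag{11}$$

*The error of the oracle.* Since $1-\|x_l\|^2=2-\|\phi_l\|^2$,

$$Q=\sum_{s=0}^t\binom ts2^{t-s}(-1)^s\sum_{l\in\mathcal I}\lambda_la_l\,\|\phi_l^{\otimes s}\|^2\,\langle\phi_l^{\otimes t},\Psi\rangle^2\,\phi_l.$$

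The absolute values of the outer coefficients sum to $3^t$. Also $\mathbb E\,\Psi\Psi^\top\preceq(2+\sigma^2)^tI\preceq3^tI$. Put $e_{l,s}=\|(I-\Pi_s)\phi_l^{\otimes s}\|$. We pass from $Q$ to $\widehat Q$ by three replacements.

- Replacing $\|\phi_l^{\otimes s}\|^2$ by $\|\Gamma_s\phi_l^{\otimes s}\|^2$ changes that factor by $e_{l,s}^2$.
- Replacing $\langle\phi_l^{\otimes t},\Psi\rangle$ by $\langle\Pi_t\phi_l^{\otimes t},\Psi\rangle$ changes it by a variable with second moment at most $3^te_{l,t}^2$. Both inner products have second moment at most $6^t$.
- Replacing $\mathbf T_{1,s}$ by $\widehat{\mathbf T}_{1,s}$ changes the inner sum by at most $\xi\|\Gamma_t\Psi\|^2$, whose mean is at most $\xi k3^t$.

By (8) and Cauchy–Schwarz, $\mathbb E\|\widehat Q-Q\|\le e^{O(t)}\sqrt\xi$, with an absolute hidden constant. For large $b$, we therefore have $\|\widehat Q-Q\|\le e^{-4t}$ with probability at least $9/10$.

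By (11), the output is then within $R(0.34\alpha+O(e^{-t}))\le r/2$ of $\mu_j$. The four failure events have total probability at most $4/10$, which proves the claim. ∎

### 4.3 Learning the Centers Below the Clustering Threshold

We apply Refine until the radius is $r=A\sqrt L$, where $A$ is a large absolute constant chosen below. From now on $R=7r$. The points $x_j$ with $j\in\mathcal I$ lie in the unit ball and are $\delta$-separated, where $\delta=\Delta/R\le1$. The next lemma is where the exponent $E$ comes from.

**Lemma 4.6.** *There is an absolute constant $C_3\ge1$, independent of $A$, such that the following holds for $t=\lceil C_3R\sqrt L\,\rceil$. There are tensors $P_j$ with $\|P_j\|\le e^t$ and $\langle P_j,\phi_l^{\otimes t}\rangle=\mathbf 1[j=l]$ for all $j,l\in\mathcal I$.*

*Proof.* It suffices to show that Theorem 2.1 applies with $T=O(R\sqrt L)$.

Suppose that $\Delta\ge k^{-1/2}$. By comparing volumes, the number of points is at most $k'=\min\{k,(3/\delta)^d\}$. Since $R^2\ge\log k\ge\Delta^2$, we have $(2/\delta)^2\ge2+\Delta^{-2}\log k$. We also have $3/\delta\le(2/\delta)^2$. Therefore

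$$1+\frac{\log k'}{\log(2/\delta)}\le1+2\min\Big\{d,\ \frac{\log k}{\log(2+\Delta^{-2}\log k)}\Big\}\le3m.$$

So $T\le3mR/\Delta=3R\sqrt E\le3R\sqrt L$.

Suppose instead that $\Delta<k^{-1/2}$. Then $R^2\ge L\ge E\ge k$, so $\delta<1/k$. The last part of Theorem 2.1 applies with

$$T=k\log\frac R{\sqrt k}+k\log\frac e{\sqrt k\,\Delta}\le R\sqrt k+E\le2R\sqrt L.\qquad∎$$

The following algorithm solves a regularized matrix pencil. One matrix weights component $j$ by $\lambda_ja_j$, and the other weights it by $\lambda_ja_j^2$. A component that is too light to be resolved by the first therefore contributes almost nothing to their quotient.

> **Algorithm 2: PencilResolve$(\mathcal C,c)$**
>
> 1. Call the oracle at $c$, with $t$ as in Lemma 4.6 and $\xi=e^{-b't}$.
> 2. Let $W=\widehat{\mathbf T}_{1,0}(\cdot,\cdot,e_0)+\sqrt\xi\,I$. For $g\in\mathbb R^{d+1}$, define
> $$Z_g=W^{-1/2}\,\widehat{\mathbf T}_{2,0}(\cdot,\cdot,g)\,W^{-1/2}.$$
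> 3. Draw $g\sim N(0,I_{d+1})$ and compute an orthonormal eigenbasis of $Z_g$.
> 4. For each vector $o$ in this basis, let $z_i=o^\top Z_{e_i}o$ for $0\le i\le d$. If $z_0\ge1/3$, output
> $$\widehat\mu=c+R\,\frac{(z_1,\dots,z_d)}{z_0},\qquad\widehat\lambda=\frac{\langle\Gamma_te_0^{\otimes t},\ W^{1/2}o\rangle^2}{z_0}.$$

**Lemma 4.7.** *For sufficiently large absolute constants $b'$ and $A$,* PencilResolve *runs in time $e^{O(L)}$, and the following holds with probability at least $1-3e^{-5L}$. Every output pair is within $\epsilon$ of some true pair $(\mu_j,\lambda_j)$, and every $j$ with $\|\mu_j-c\|\le r$ is represented.*

*Proof.* We first analyze the algorithm assuming that the oracle succeeds. Call a quantity *negligible* if it is at most $e^{O(t)}\xi^{1/16}$, where the hidden constant depends on neither $b'$ nor $A$. Since $t\ge L$ and $t\ge R$, each of $k,d,R,1/\delta,1/\lambda_{\min},1/\epsilon$ is $e^{O(t)}$. All sums are over $\mathcal I$ unless stated otherwise.

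*Whitening.* Put $w_j=\lambda_ja_j$, $\Sigma=\sum_jw_jv_jv_j^\top$ and $\rho=\sqrt\xi$. Then $\Sigma+\frac\rho2I\preceq W\preceq\Sigma+2\rho I$. So the vectors $y_j=\sqrt{w_j}\,W^{-1/2}v_j$ satisfy

$$\sum_jy_jy_j^\top\preceq I,\qquad\Big\|Z_g-\sum_ja_j\langle g,\phi_j\rangle\,y_jy_j^\top\Big\|_{\rm op}\le2\rho\|g\|\quad\text{for all }g.\tag{12}$$

Call $j$ *heavy* if $a_j\ge\sqrt\rho$. We show that the heavy $y_j$ are nearly orthonormal. Let $p_j=\Gamma_tP_j$, with $P_j$ from Lemma 4.6, and put $\tau=e^t\sqrt\rho$. By (8),

$$\sum_lw_l\big(\langle p_j,v_l\rangle-\mathbf 1[j=l]\big)^2\le e^{2t}\xi\le\tau^2.$$

It follows that $\sqrt{w_j}\langle p_j,v_j\rangle\ge\sqrt{w_j}-\tau$ and

$$p_j^\top Wp_j\le(\sqrt{w_j}+\tau)^2+2\tau^2\le(\sqrt{w_j}+2\tau)^2.$$

If $j$ is heavy, then $w_j\ge e^{-t}\sqrt\rho$, and Cauchy–Schwarz gives

$$\|y_j\|\ge\frac{\sqrt{w_j}\,\langle p_j,v_j\rangle}{\sqrt{p_j^\top Wp_j}}\ge1-\frac{3\tau}{\sqrt{w_j}}\ge1-3e^{3t/2}\xi^{1/8}.$$

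The first part of (12) implies that $\|y_j\|\le1$ and $\sum_{l\ne j}\langle y_j,y_l\rangle^2\le\|y_j\|^2-\|y_j\|^4$. So the Gram matrix of the heavy $y_j$ differs negligibly from the identity. By polar decomposition, there are orthonormal vectors $o_j$, one for each heavy $j$, with $\|o_j-y_j\|$ negligible.

The remaining indices contribute at most $\sqrt{2\rho}\,\|g\|$ in operator norm to the second sum in (12). Hence there is a negligible $\nu$ such that

$$\Big\|Z_g-\sum_{j\text{ heavy}}\langle g,a_j\phi_j\rangle\,o_jo_j^\top\Big\|_{\rm op}\le\nu\|g\|\qquad\text{for all }g.\tag{13}$$

*Eigenvalue gaps.* Call $j$ *central* if $a_j\ge1/8$. Central indices are heavy. The linear map $(s,x)\mapsto x-sx_l$ has operator norm at most $\sqrt2$, annihilates $\phi_l$, and sends $\phi_j$ to $x_j-x_l$. So for central $j$ and every $l\ne j$,

$$\|a_j\phi_j-a_l\phi_l\|\ge\delta/12,\qquad\|a_j\phi_j\|\ge\delta/12.$$

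Let $\gamma=\delta e^{-5L}/(12k^2)$, and recall that $\Pr[|\langle g,v\rangle|\le\gamma]\le\gamma/\|v\|$. Except with probability $e^{-5L}$, every central eigenvalue $\langle g,a_j\phi_j\rangle$ in (13) is at distance at least $\gamma$ from zero and from the other eigenvalues. By Markov's inequality, $\|g\|\le e^{3L}$ except with probability $e^{-5L}$.

Since $1/\gamma=e^{O(t)}$, the Davis–Kahan theorem applies. For each central $j$, the computed eigenbasis contains a vector $\widehat o_j$ at negligible distance from $\pm o_j$.

*The output.* Apply (13) to the coordinate vectors. For any unit vector $o$, the vector $z$ in Step 4 is at negligible distance from

$$\sum_{j\text{ heavy}}a_j\langle o,o_j\rangle^2\phi_j.$$

If a basis vector $o$ is not one of the $\widehat o_j$, then it is orthogonal to all of them. In that case $z_0$ exceeds $1/8$ by at most a negligible amount, and $o$ produces no output.

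If $o=\widehat o_j$, then $z$ is at negligible distance from $a_j\phi_j$. Any resulting $\widehat\mu$ is thus at negligible distance from $\mu_j$. An output is produced whenever $a_j\ge1/2$, which by Lemma 4.2 includes all $j$ with $\|\mu_j-c\|\le r$.

For the weights, (8) shows that

$$\langle\Gamma_te_0^{\otimes t},\ W^{1/2}y_j\rangle=\sqrt{w_j}\,\langle e_0^{\otimes t},\ \Pi_t\phi_j^{\otimes t}\rangle$$

is within $\sqrt\xi$ of $\sqrt{w_j}$. As $\|W\|_{\rm op}\le2^t+2$, the estimate $\widehat\lambda$ differs negligibly from $w_j/a_j=\lambda_j$.

*The constants.* Choose $b'$ so large that all the negligible quantities above are less than $\epsilon/100$. This choice does not depend on $A$. Lemma 4.4 requires $r^2\ge C_{b'}t$. Here $r^2=A^2L$ while $t=O(AL)$, so the requirement holds for large $A$. With $A$ fixed, we have $t=O(L)$, and the running time is $e^{O(L)}$. ∎

### 4.4 Approximating the Local Moments

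We implement the oracle with the iterated projections of [LL22, DK24].

*Proof of Lemma 4.4.* Let $1\le s\le5t$ and $h\in\{1,2\}$. Let $\Lambda$ be a linear map on $(\mathbb R^{d+1})^{\otimes s}$ with $D$ orthonormal rows that can be applied efficiently to tensor products of vectors. We first show how to estimate

$$\sum_{j\in\mathcal I}\lambda_ja_j^h\,\Lambda\phi_j^{\otimes s}.\tag{14}$$

Split a sample into three views $Y^{(1)},Y^{(2)},Y^{(3)}$, and split the last one into $s$ views $Y_1,\dots,Y_s$. Form the vector

$$\mathbf 1\big[Y^{(1)},\dots,Y^{(h)}\in V_c\big]\cdot\Lambda\bigotimes_{i=1}^s\phi\big((Y_i-c)/R\big),$$

and average over $N$ samples.

For the analysis, replace this vector by zero whenever the sample's component lies outside $\mathcal I$. By Lemma 4.2, this changes the average with probability at most $Ne^{-r^2/2}$. The modified vector has mean exactly (14). Conditioned on a component in $\mathcal I$, the $s$ factors are independent. Each has second moment matrix at most $(2+3s/R^2)I\preceq3I$, provided $C_b\ge1$. So the modified average has mean squared error at most $3^sD/N$.

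Let $\xi'=\xi/(k2^{t+1})$. We will make at most $5t$ such estimates, each from fresh samples and each with $D\le\mathrm{poly}(k,d)$. By Chebyshev's inequality, some $N=e^{O_b(t)}$ makes all the modified averages $\xi'$-accurate, except with probability $e^{-5L}/2$. For large $C_b$ we also have $5tNe^{-r^2/2}\le e^{-5L}/2$. Assume from now on that all estimates are $\xi'$-accurate.

*The maps.* Given $\Gamma_{s-1}$, put $z_j=(\Gamma_{s-1}\otimes I)\phi_j^{\otimes s}$. The matrix $\Sigma_s=\sum_{j\in\mathcal I}\lambda_ja_jz_jz_j^\top$ has the form (14) and has rank at most $k$. Estimate it and symmetrize the estimate. Let the columns of $U$ be its top $k$ eigenvectors, or all of them if there are fewer. Set

$$\Gamma_s=U^\top(\Gamma_{s-1}\otimes I).$$

This map has orthonormal rows, and it can be applied to a tensor product one factor at a time.

By Weyl's inequality, the discarded eigenvalues are at most $\xi'$. So the compression of $\Sigma_s$ to the orthogonal complement of the columns of $U$ has operator norm at most $2\xi'$, and hence trace at most $2k\xi'$. Let $\varepsilon_s$ denote the left side of (8). We have

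$$\|(I-\Pi_s)\phi_j^{\otimes s}\|^2=\|\phi_j\|^2\,\|(I-\Pi_{s-1})\phi_j^{\otimes(s-1)}\|^2+\|(I-UU^\top)z_j\|^2.$$

Thus $\varepsilon_s\le2\varepsilon_{s-1}+2k\xi'$. As $\varepsilon_0=0$, this gives $\varepsilon_s\le\xi$ for all $s\le t$.

*The tensors.* Estimate (14) at order $2s+2t+1\le5t$, with $\Lambda=\Gamma_s\otimes\Gamma_s\otimes\Gamma_t\otimes\Gamma_t\otimes I$. Taking the trace over the first two modes gives $\mathbf T_{h,s}$ to within $\sqrt k\,\xi'\le\xi$. Symmetrizing does not increase the error. ∎

We can now assemble the full algorithm.

> **Algorithm 3: LearnMixture**
>
> 1. Let $J\ge0$ be the least integer with $2^JA\sqrt L\ge2\sqrt d$. Set $r=2^JA\sqrt L$, and let $\mathcal C$ consist of $\lfloor e^{3L}\rfloor$ samples.
> 2. Repeat $J$ times: replace $\mathcal C$ by Refine$(\mathcal C,r)$ and halve $r$.
> 3. Run PencilResolve$(\mathcal C,c)$ for every $c\in\mathcal C$.
> 4. Return a maximal subset of the resulting pairs whose centers are $\Delta/2$-separated.

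*Proof of Theorem 4.1.* Take $A$ large enough for Lemma 4.7, with $A^2\ge\max\{C_2,64\}$. A sample lies within $2\sqrt d$ of its center with probability at least $3/4$. So the initial list is an $r$-cover except with probability $e^{-2L}$.

There are $J\le L$ calls to Refine and at most $e^{3L}$ calls to PencilResolve. By Lemmas 4.5 and 4.7, the total failure probability is at most $(2L+4)e^{-2L}<1/10$, and the total cost is $e^{O(L)}$.

When all calls succeed, each pair from Step 3 is within $\epsilon\le\Delta/10$ of a true pair, and every component is represented. Step 4 therefore keeps exactly one pair for each component. ∎

## 5 Information Theoretic Lower Bound

We now construct two mixtures that are hard to tell apart. The construction uses at most $m$ of the $d$ available dimensions.

**Theorem 5.1.** *There is an absolute constant $c>0$ such that the following holds for all $k\ge2$, $d\ge1$ and $\Delta>0$. There are $\Delta$-separated mixtures $\mathcal M,\mathcal M'$ in $\mathbb R^d$, each with $k$ equally weighted components, such that some center of $\mathcal M$ is at distance at least $\Delta$ from every center of $\mathcal M'$, and*

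$$d_{\rm TV}(\mathcal M,\mathcal M')\le\min\{1/k,\ e^{-cE}\}.$$

*Consequently, estimating the centers to error less than $\Delta/2$ with probability $2/3$ requires at least $\frac13\max\{k,e^{cE}\}$ samples.*

We match moments using the Borsuk–Ulam theorem, as was done for univariate mixtures in [HP15].

**Lemma 5.2.** *Let $1\le n\le d$ and $t\ge n$ be integers. Suppose that $\binom{t+n}n\le k$ and $q:=400\Delta^2t/n^2\le1/2$. Then there are mixtures with the structure described in Theorem 5.1 whose total variation distance is at most $q^{t/2}$.*

*Proof.* Let $D=\binom{t+n}n\le(2et/n)^n$. By comparing volumes, a maximal $2\Delta$-separated subset of the ball of radius $11\Delta t/n$ in $\mathbb R^n$ has at least $(5.5t/n)^n\ge D$ points. Choose $D$ of them, $p_1,\dots,p_D$, and a vector $v\in\mathbb R^n$ of length $\Delta/2$.

For $s$ on the boundary of the cube $[-1,1]^D$, consider the points $p_j+s_jv$. Summing each nonconstant monomial of degree at most $t$ over these points defines a continuous map from this boundary to $\mathbb R^{D-1}$. By the Borsuk–Ulam theorem, the map takes the same value at some $s$ and at $-s$.

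Give $\mathcal M$ the centers $p_j+s_jv$, and give $\mathcal M'$ the centers $p_j-s_jv$. Add the same $k-D$ distant, well-separated centers to both. Each mixture is $\Delta$-separated. Some $j$ has $|s_j|=1$, and then $p_j+s_jv$ is at distance at least $\Delta$ from every center of $\mathcal M'$.

After cancelling the added centers, write $\mathcal M-\mathcal M'=\sum_iu_iN(z_i,I)$. Here $\|u\|_1\le2$ and $\|z_i\|\le R:=12\Delta t/n$, and $\sum_iu_iz_i^{\otimes a}=0$ for all $a\le t$. For a standard Gaussian $X$, Cauchy–Schwarz gives

$$4\,d_{\rm TV}(\mathcal M,\mathcal M')^2\le\mathbb E\Big(\sum_iu_ie^{\langle z_i,X\rangle-\|z_i\|^2/2}\Big)^2=\sum_{a>t}\frac{\|\sum_iu_iz_i^{\otimes a}\|^2}{a!}\le4\sum_{a>t}\Big(\frac{eR^2}t\Big)^a.$$

Since $eR^2/t\le q\le1/2$, the right side is at most $4q^t$. ∎

*Proof of Theorem 5.1.* Moving a single center of any equally weighted mixture far away gives a pair at distance at most $1/k$. It remains to find a pair at distance $e^{-\Omega(E)}$. The same pair does this whenever $E=O(\log k)$.

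Suppose that $\Delta\ge k^{-1/2}$. Let $n=\max\{1,m-1\}$, so that $m/2\le n\le2\log k$, and let $t=\lfloor n^2/(800\Delta^2)\rfloor$. If $t<n$, then $E\le4n^2/\Delta^2\le3200n=O(\log k)$, and we are done. Otherwise $q\le1/2$ and

$$\binom{t+n}n\le\Big(\frac{6t}n\Big)^n\le\Big(\frac n{100\Delta^2}\Big)^n\le k.$$

For $n=1$, the last inequality follows from $\Delta^2\ge1/k$. For $n>1$, it follows from $n\le2\log k$ and $n<\log k/\log(2+\Delta^{-2}\log k)$. Lemma 5.2 now gives distance at most $2^{-t/2}$, and $t\ge E/6400$.

Suppose that $\Delta<k^{-1/2}$, and take $n=1$. There are three cases.

- If $k\ge1200$, let $t=\lfloor k/1200\rfloor$. Then $q\le k\Delta^2/e$, and Lemma 5.2 gives distance at most $e^{-E/4800}$.
- If $k<1200$ and $\Delta\le1/400$, let $t=1$. The distance is at most $\sqrt\Delta$, while $E=O(\log(1/\Delta))$.
- Otherwise $E=O(1)$, and the first pair suffices.

Finally, an estimator with error less than $\Delta/2$ distinguishes the two mixtures. If it uses $N$ samples and succeeds with probability $2/3$, then $N\cdot d_{\rm TV}(\mathcal M,\mathcal M')\ge1/3$. ∎

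*Proof of Corollary 1.3.* We always have $m=O(\min\{d,\log k\})$. So $\Delta=\Omega(\Delta_*)$ implies $E=O(\log k)$, and Theorem 4.1 applies.

Now let $\Delta=o(\Delta_*)$, so that $x=\Delta^{-2}\log k$ tends to infinity. If $\Delta<k^{-1/2}$, then $E\ge k$. Otherwise

$$\frac E{\log k}\ge\min\Big\{\frac{d^2}{\Delta^2\log k},\ \frac x{\log^2(2+x)}\Big\}\to\infty.$$

In both cases, Theorem 5.1 gives a superpolynomial lower bound. ∎

## 6 Conclusion and Open Problems

For mixtures of identity-covariance Gaussians, the worst-case time and sample complexities of parameter learning are polynomially related at every separation. Up to a polynomial, the hardest instances are dense packings in the effective dimension (1), and extra dimensions do not help the adversary. We close with two directions that our results leave open.

**Unequal variances.** We use the common, known covariance both to split samples and to estimate moments. What is the analogue of $E$ when the components are spherical with different unknown variances, and separation is measured relative to their standard deviations?

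**The constant in the exponent.** We have not optimized constants. At separation $\gamma\sqrt{\log k}$, the sample complexity is polynomial in $k$ for every fixed $\gamma>0$, and we have determined the order of its degree as $\gamma\to0$. Finding the exact degree may require the sharp constant in an estimate like Theorem 2.1, much as the exact diffraction limit in [CM21] is tied to a sharp Ingham inequality in the plane.

## References

[ABG+14] J. Anderson, M. Belkin, N. Goyal, L. Rademacher and J. Voss. The more, the merrier: the blessing of dimensionality for learning large Gaussian mixtures. COLT 2014.

[BS15] M. Belkin and K. Sinha. Polynomial learning of distribution families. *SIAM J. Comput.*, 2015.

[CM21] S. Chen and A. Moitra. Algorithmic foundations for the diffraction limit. STOC 2021. arXiv:2004.07659.

[CN20] S. Chakraborty and H. Narayanan. A Fourier analytique approach to Gaussian mixture learning. arXiv:2004.05813.

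[Das99] S. Dasgupta. Learning mixtures of Gaussians. FOCS 1999.

[DD26] Do Ngoc Tuan and Dao Quang Hiep. Optimal recovery from moments and polynomial-time density estimation for Gaussian location mixtures. arXiv:2611.36890.

[DK20] I. Diakonikolas and D. M. Kane. Small covers for near-zero sets of polynomials and learning latent variable models. FOCS 2020.

[DK24] I. Diakonikolas and D. M. Kane. Implicit high-order moment tensor estimation and learning latent variable models. arXiv:2411.15669.

[DKS18] I. Diakonikolas, D. M. Kane and A. Stewart. List-decodable robust mean estimation and learning mixtures of spherical Gaussians. STOC 2018.

[DWYZ23] N. Doss, Y. Wu, P. Yang and H. H. Zhou. Optimal estimation of high-dimensional Gaussian location mixtures. *Ann. Statist.*, 2023.

[GKL24] K. Gatmiry, J. Kelner and H. Lee. Learning mixtures of Gaussians using diffusion models. arXiv:2404.18869.

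[HK15] Q. Huang and S. M. Kakade. Super-resolution off the grid. NeurIPS 2015.

[HL18] S. B. Hopkins and J. Li. Mixture models, robustness, and sum of squares proofs. STOC 2018.

[HP15] M. Hardt and E. Price. Tight bounds for learning a mixture of two Gaussians. STOC 2015.

[HV96] J. J. Holt and J. D. Vaaler. The Beurling–Selberg extremal functions for a ball in Euclidean space. *Duke Math. J.*, 1996.

[Ing36] A. E. Ingham. Some trigonometrical inequalities with applications to the theory of series. *Math. Z.*, 1936.

[KKLZ26] A. Kalavasis, P. K. Kothari, S. Li and M. Zampetakis. Learning mixture models via efficient high-dimensional sparse Fourier transforms. arXiv:2601.05157.

[KL05] V. Komornik and P. Loreti. *Fourier Series in Control Theory*. Springer, 2005.

[KSS18] P. K. Kothari, J. Steinhardt and D. Steurer. Robust moment estimation and improved clustering via sum of squares. STOC 2018.

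[LL22] A. Liu and J. Li. Clustering mixtures with almost optimal separation in polynomial time. STOC 2022.

[Moi15] A. Moitra. Super-resolution, extremal functions and the condition number of Vandermonde matrices. STOC 2015.

[MV10] A. Moitra and G. Valiant. Settling the polynomial learnability of mixtures of Gaussians. FOCS 2010.

[QGR+22] M. Qiao, G. Guruganesh, A. S. Rawat, A. Dubey and M. Zaheer. A Fourier approach to mixture learning. NeurIPS 2022.

[RV17] O. Regev and A. Vijayaraghavan. On learning mixtures of well-separated Gaussians. FOCS 2017.

[VW04] S. Vempala and G. Wang. A spectral algorithm for learning mixture models. *J. Comput. Syst. Sci.*, 2004.
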